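\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:ex}}
\newtheorem*{thmC}{Theorem \ref{thm:cayley}}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bM}{\overline{\mathcal{M}}}
\newcommand{\bN}{\overline{\mathcal{N}}}
\newcommand{\age}{\operatorname{age}}

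\begin{document}

\title[Minimal rational tangents of codimension one]{Minimal rational tangents of codimension one\\ and Du Val singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the projective orbifolds of Picard number one and dimension $n\ge3$ with a variety of minimal rational tangents of codimension one. This hypersurface is not assumed to be smooth, and the curves are not assumed to have minimal degree. Up to finite quotients the orbifolds form an $ADE$ list of weighted hypersurfaces with compound Du Val cones. The only smooth one is the quadric, and types $D$ and $E$ give new causal structures with singular cones. We also show that no Cayley structure arises from minimal rational curves on a projective fourfold, answering a question of Kry\'nski and Makhmali.
\end{abstract}

\keywords{Causal geometry, varieties of minimal rational tangents, Fano orbifolds, Du Val singularities, Cayley's ruled cubic}
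\maketitle
\tableofcontents

\section{Introduction}

This article determines the causal structures that are traced out by rational curves on Fano orbifolds of Picard number one. A causal structure is a field of hypersurfaces in the projectivized tangent spaces of a manifold. In algebraic geometry such fields are produced by the following families of curves.

\begin{definition}
Let $Y$ be a normal projective variety of dimension $n$. An irreducible component $\cK$ of the space of rational curves on $Y$ is a \emph{causal family} if its members have anticanonical degree $n$, and the members through a general point $x$ form a nonempty complete family and lie in the smooth locus of $Y$.
\end{definition}

On a manifold, this is a locally unsplit dominating family of degree $n$. The tangent directions of its members at $x$ fill a hypersurface $\cC_x\subset\PP T_xY$, the \emph{variety of minimal rational tangents} (VMRT).

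Let us recall what is known. The largest possible degree of a locally unsplit family is $n+1$, and it characterizes $\PP^n$ among manifolds \cite{CMS}. Degree $n$ is the next case. Miyaoka \cite{Miy} stated that a Fano manifold of Picard number one whose free rational curves have least degree $n$ is a quadric. Dedieu and H\"oring \cite{DH} pointed out a gap, and gave a proof when \emph{all} rational curves have degree at least $n$. Hwang \cite{Hwa13} described the manifolds of dimension at least four for which $\cC_x$ is a \emph{smooth} hypersurface, and showed that in Picard number one smoothness of $\cC_x$ forces a quadric. Casagrande and Druel \cite{CD} then found causal families with singular $\cC_x$, and classified the Fano manifolds of Picard number three with a causal family.

On the differential geometric side, Kry\'nski and Makhmali \cite{KM} studied the causal structures whose cones are Cayley's ruled cubic, and asked whether one of them can be a VMRT structure. For local rigidity of other ruled cones see \cite{FK}.

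We will see that singular cones are governed by the Du Val singularities. Consider the following data, where $a,b\ge1$, $r\ge2$, and $F_0$ has degree $d=d_1+d_2+d_3-1$ when $u_i$ has weight $d_i$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
\text{type}&(d_1,d_2,d_3)&F_0&(p_i)&d!/(d_1!\,d_2!\,d_3!)\\ \hline
A_{a+b-1}&(1,a,b)&u_1^{a+b}+u_2u_3&(a,b)&\binom{a+b}{a}\\
D_{r+2}&(2,r,r+1)&u_1^{r+1}+u_1u_2^2+u_3^2&(2,2,r)&\frac{(2r+2)!}{2\,r!\,(r+1)!}\\
E_6&(3,4,6)&u_1^4+u_2^3+u_3^2&(2,3,3)&4620\\
E_7&(4,6,9)&u_1^3u_2+u_2^3+u_3^2&(2,3,4)&1021020\\
E_8&(6,10,15)&u_1^5+u_2^3+u_3^2&(2,3,5)&77636318760
\end{array}
\]
Classically, $\CC[u_1,u_2,u_3]/(F_0)$ is the anticanonical ring of the orbifold line with orbifold points of orders $p_i$.

\begin{definition}
A \emph{Du Val hypersurface} is a hypersurface
\[
\{F(z_1,\dots,z_{n-1},u_1,u_2,u_3)=0\}\subset\PP(1^{n-1},d_1,d_2,d_3)
\]
of degree $d$ whose affine cone is smooth away from the origin, with $F(0,u)=F_0(u)$ as in the table.
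\end{definition}

One can take $F=F_0+\sum z_i^d$. Type $A_1$ is the quadric. Our main result is the following.

\begin{thmA}
Let $Y$ be a projective variety of dimension $n\ge3$ with quotient singularities and Picard number one. Then $Y$ has a causal family if and only if it is the quotient of a Du Val hypersurface by a finite group acting freely outside a finite set.
\end{thmA}

In particular, a Fano manifold of Picard number one with a locally unsplit dominating family of degree $n$ is a quadric (Corollary \ref{cor:quadric}). This contains the statement of Miyaoka and the characterizations of the quadric in \cite{DH,Hwa13}.

The article is organized as follows. In Section \ref{sec:lines} we study the curves obtained by smoothing $k$ members of $\cK$. A connectedness argument, which needs $n\ge3$, shows that when they pass through $k$ general points, they can break at one of these points only by splitting off a member of $\cK$.

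In Section \ref{sec:glue} we show that every free curve is a summand of such a curve. We use gluing of sprays, as in Oka theory \cite{For}. Approximation by grafting rational curves appears in \cite{Gou,DGX}. Proposition \ref{prop:link}(b) is an analogue, for an open variety, of the integral Hodge conjecture for one-cycles on rationally connected varieties \cite{HW,TX}. We need control of deformation classes, so we give a direct proof.

In Section \ref{sec:descent} we deduce that $-K_Y$ is divisible by $n$ on a finite cover, and that the singular points of the cover have type $\frac1{p_i}(1,\dots,1)$. Dimension counts for orbifold curves were related to singularities in a similar way in \cite{LZ}. In Section \ref{sec:class} the Riemann--Roch theorem gives $\sum(1-1/p_i)<2$, and the classification follows. Section \ref{sec:ex} proves the converse.

\begin{thmB}
A Du Val hypersurface of dimension $n\ge3$ has a unique causal family. Its VMRT is an irreducible hypersurface of degree $d!/(d_1!\,d_2!\,d_3!)$, which is smooth exactly in type $A$ with $\min(a,b)=1$.
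\end{thmB}

The examples of \cite{CD} with singular VMRT are blow-ups of those of type $A$. Types $D$ and $E$ appear to be new. Blowing up their three singular points gives projective manifolds of Picard number four with a causal family.

We do not classify all projective manifolds of higher Picard number with a causal family. Theorem \ref{thm:main} covers those that contract, away from the curves through a general point, to an orbifold of Picard number one. We expect that the only others are fibred in projective spaces over a curve. The question of \cite{KM} is settled in Section \ref{sec:cayley} without any such restriction.

\begin{thmC}
Cayley's ruled cubic is not the VMRT at a general point of a locally unsplit dominating family of rational curves on a smooth projective fourfold.
\end{thmC}

\subsection*{Conventions}
We work over $\CC$. A rational curve $f$ is \emph{free}, or \emph{very free}, if $f^*T$ is nef, or ample. The following facts from \cite[Ch.~II]{Kol96} are used without comment. A curve through a very general point is free. A general deformation of a free curve avoids a given subset of codimension two and is transverse to a given divisor. A tree of free curves is unobstructed, and can be smoothed with one point fixed. The same deformation theory applies to twisted curves \cite{AV} in a smooth orbifold.

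For a locally unsplit family and a general point $x$, the normalized space $\cK_x$ of members through $x$ is smooth and projective. The tangent map $\tau\colon\cK_x\to\cC_x$ is a finite birational morphism \cite{Keb,HM}. We put $L=\tau^*\cO(1)$.

\section{Lines and quasi-maps}\label{sec:lines}

In this section we set up the spaces of curves that will be used and prove the basic connectedness result. Until the end of Section \ref{sec:class}, $Y$ is as in Theorem \ref{thm:main} and $\cK$ is a causal family. We write $U$ for the smooth locus, $\cY$ for the smooth orbifold underlying $Y$, and $H=-\frac1nK_Y$. The \emph{degree} of a curve is its intersection number with $H$. A \emph{line} is a free member of $\cK$ contained in $U$. It has degree one.

\subsection{First properties}
Let $D_x\subset U$ be the union of the lines through a general point $x$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
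\item[(a)] $D_x$ is an ample divisor and $Y\setminus U$ is finite. No point lies on $D_x$ for a dense set of points $x$. If $F\subset Y$ is irreducible, locally closed and of positive dimension, then $F\cap D_x$ is a nonempty divisor in $F$ for general $x$.
\item[(b)] The group $\pi_1(U)$ is finite. The finite cover of $Y$ defined by the universal cover of $U$ has Picard number one and a causal family.
\item[(c)] No irreducible component of $\cC_x$ is a cone.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\dim\cK_x=n-2$, and by bend-and-break finitely many lines join $x$ to any other point. So $D_x$ is a divisor. It is ample and misses $Y\setminus U$, which is therefore finite. If the lines through one point covered $Y$, a general one would be very free, of anticanonical degree at least $n+1$. Finally $D_x$ meets $\overline F$, but contains neither $F$ nor a component of $\overline F\setminus F$.

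(b) By (a), two general points are joined by two lines. Smoothing them gives a dominant map $T\times\PP^1\to U$ that contracts $T\times\{\infty\}$, with $T$ smooth and connected. The image of the fundamental group is trivial and has finite index.

Lines lift to the cover and give a causal family there. The preimage $D$ of $D_x$ is ample, so its components are connected through subvarieties of dimension $n-2\ge1$. Each component is swept out by a complete family of irreducible rational curves through a point, so all curves in it are numerically proportional \cite[II.4.21]{Kol96}. Hence this holds on all of $D$. A class $A$ of degree zero on these curves has $A\cdot D^{n-1}=A^2\cdot D^{n-2}=0$, and so vanishes by the Hodge index theorem.

(c) Suppose that a component is a cone. Its rulings lift to a covering family of rational curves of $L$-degree one through a fixed point of $\cK_x$. They have anticanonical degree at least $n-1$, so $K_{\cK_x}+(n-2)L$ is not nef. By \cite{Fuj} this component of $(\cK_x,L)$ is $(\PP^{n-2},\cO(1))$. Since $\cK$ is irreducible, $\cC_x$ is a union of hyperplanes. The components of a linear VMRT are disjoint \cite[Prop.~2.2]{Hwa07}, so there is only one. Then the $D_x$ are the leaves of a foliation. But by (a) two general ones meet at a regular point of it, a contradiction.
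\end{proof}

By (b), we assume from now on that \emph{$U$ is simply connected}.

A general line $C$ has $T_Y|_C=\cO(2)\oplus\cO(1)^{n-2}\oplus\cO$. If $y\in C$ is general, the ample subbundle is tangent to $D_y$ along $C$, and its fibre at $y$ is the affine tangent space of $\cC_y$. Hence (c) has the following consequence.
\begin{equation}\label{eq:sweep}
\parbox{0.85\textwidth}{Let $F$ be a germ of a curve at a general point $y$. The lines meeting $F$ that are close to a given component of $\cK_y$ sweep out an open subset of $Y$.}
\end{equation}

\subsection{Quasi-maps}
Embed $Y$ by a very ample multiple $eH$, and write $\widehat F$ for the affine cone over $F\subset Y$. A \emph{quasi-map} of degree $h\in\frac1e\ZZ$ is a nonzero tuple $f$ of binary forms of degree $eh$ with values in $\widehat Y$, taken up to a scalar. Quasi-maps of degree $h$ form a projective variety.

For an effective divisor $Z$ on $\PP^1$ with coefficients in $\frac1e\ZZ$, let $Z\cdot f$ be the product of $f$ and the form with divisor $eZ$. Every quasi-map is uniquely $Z\cdot f^\flat$ with $f^\flat\colon\PP^1\to Y$ a morphism. We call $Z$ its \emph{base divisor}. Thus $f(s)=0$ means that $s$ is a base point. We write $f(s)=x$ or $f(s)\in D_x$ only when it is not. An irreducible set of quasi-maps is \emph{dominant} if evaluation at a general point of $\PP^1$ maps it dominantly to $Y$.

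Stable maps to $\PP^1\times Y$ of degree one over $\PP^1$ map to quasi-maps \cite{Giv}. The component dominating $\PP^1$, called the \emph{handle}, gives $f^\flat$. A tree of degree $\mu$ over $s$ contributes $\mu[s]$ to the base divisor.

A \emph{family} is an irreducible component $\cN$ of $\operatorname{Hom}(\PP^1,U)$ with free general member. In degree $h$ it has dimension $n(h+1)$. A \emph{pin} is a pair $(t_i,x_i)\in\PP^1\times U$, and \emph{sets of pins are always very general}. For a set $S$ of pins put
\[
\cN(S)=\{f\in\cN: f(t_i)=x_i\text{ for all }i\},
\]
and let $\bN$ and $\bN(S)$ be the closures among quasi-maps. By generality, $\bN(S)$ contains every member of $\bN$ with $f(t_i)=x_i$ for all $i$. Fix lifts $\widehat x_i\in\widehat Y$. On $\bN(S)$ we have $f(t_i)=c_i(f)\,\widehat x_i$ for a linear form $c_i$. So $\{c_i=0\}$, the locus with a base point at $t_i$, is an ample divisor.

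Let $(s',x')$ be a further pin. Then:
\begin{equation}\label{eq:tooth}
\parbox{0.85\textwidth}{If $f\in\bN(S)$ and $f(s')\in D_{x'}$, then $[s']\cdot f$ is a limit of curves satisfying all the pins, obtained by attaching a line to members of $\cN$ and smoothing.}
\end{equation}
Indeed, by Lemma \ref{lem:basic}(a), $f$ is a limit of free members of $\cN(S)$ with the same property. For these the claim follows from generic smoothness of the evaluation map on the smooth space of free trees and on its boundary.

\subsection{Trees of lines}
Let $\cM_k$ be the union of the families obtained by smoothing trees of $k$ lines, and let $\cM_0=U$.

If two free members of $\bigcup\cM_k$ meet, the smoothings of their union belong to $\bigcup\cM_k$. To see this, move the node to a general point $y$. Monodromy is transitive on the components of the space of members of a family through $y$, so each curve degenerates to a tree of lines with $y$ fixed. A multiple cover degenerates to a tree of copies of the curve, so multiple covers of free members also belong to $\bigcup\cM_k$.

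\begin{proposition}\label{prop:conn}
Let $S$ consist of $k\ge1$ pins. Every $f\in\bM_k(S)$ with $c_k(f)=0$ has the form $[t_k]\cdot f'$, with $f'\in\bM_{k-1}$ and $f'(t_k)\in\widehat D_{x_k}$.
\end{proposition}

\begin{proof}
Let $\widetilde Q_k$ be the normalized closure of $\cM_k(S)$ among $k$-pointed stable maps to $\PP^1\times Y$, and let $\widetilde Q_k\to Q_k\to\bM_k(S)$ be the Stein factorization. The components of $Q_k$ have dimension $n$.

Call a point of $\widetilde Q_k$ \emph{regular} if it consists of a handle in $U$ and of lines attached over some of the $t_i$, where the line over $t_i$ carries the $i$-th marked point and joins $x_i$ to a different point. The handle is then constant or passes through some $x_i$, so it is free. Thus regular points are unobstructed and form an open set. By generic smoothness, $\widetilde Q_k$ is smooth there and the zero set of $c_k$ is a smooth divisor. Finitely many lines join $x_i$ to a given other point. So regular points are isolated in their fibres over $Q_k$, and we may regard them as an open subset of $Q_k$.

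We also prove, by induction, that every component of $\cM_k$ has members satisfying $k$ pins, and that the irregular locus $I_k\subset Q_k$ has dimension at most one. This is clear for $Q_0=Y$. Let $S'$ consist of the first $k-1$ pins. Let $B\subset Q_k$ be the closure of the set of regular points formed by a member of $\cM_{k-1}(S')$ and a line over $t_k$.

First, $B$ meets every component of $Q_k$. Indeed, the closure of a component $\cN$ of $\cM_k$ contains an irreducible divisor $\Delta$ of curves $f'\cup C$, with $f'\in\cM_{k-1}$ and $C$ a line. Put the last marked point on $C$. When $f'$ moves in $\cM_{k-1}(S')$, the point $f'(t_k)$ moves. By \eqref{eq:sweep}, $\Delta$ dominates $(\PP^1\times Y)^k$. It therefore dominates the Stein factorization of the evaluation map of $\cN$, and meets every component of a general fibre.

Next, $B$ has only finitely many irregular points. A point of $B$ lies over $[t_k]\cdot f'$, with $f'\in\bM_{k-1}(S')$ and $f'(t_k)\in\widehat D_{x_k}$. Since $\dim I_{k-1}\le1$ and the last pin is general, only finitely many such $f'$ come from $I_{k-1}$. Since $\dim Q_{k-1}=n$, only finitely many have $f'(t_k)=x_k$. Over any other $f'$, a point of $B$ is a limit of curves whose handles converge to a regular point of $Q_{k-1}$, and whose lines converge in the complete space $\cK_{x_k}$. This limit is regular.

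Hence any other component of $\{c_k=0\}$ meets $B$ in a finite set. But an ample divisor on an irreducible projective $n$-fold cannot be disconnected by removing a closed subset of dimension less than $n-2$ \cite[Exp.~XIII]{SGA2}. As $n\ge3$, we get $\{c_k=0\}=B$, which is the assertion. Finally, $I_k$ meets this ample divisor in a finite set, so $\dim I_k\le1$.
\end{proof}

\section{Gluing}\label{sec:glue}

In this section we relate arbitrary free curves to trees of lines. The only analytic tool is the contraction principle on a circle.

\subsection{Partial smoothing}
Let $\Pi_+$ and $\Pi_-$ be the projections of the Sobolev space $H^1(S^1,\CC^m)$ onto the nonnegative and the negative Fourier modes. If a function $\psi(t,w)$ is small in the $C^3$ norm, then the equation $w_-=-\Pi_-\psi(t,w_-)$ has a unique small solution, which depends continuously on $\psi$. It extends holomorphically outside the circle, while $w_+=w_-+\psi(t,w_-)$ extends inside.

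\begin{lemma}\label{lem:match}
Let $f_{\epsilon,w}$ be quasi-maps depending holomorphically on $(\epsilon,w)$ near $0\in\CC\times\CC^m$. Suppose that along a circle in $\PP^1$ the map $w\mapsto f_{0,w}(t)$ is a submersion to $U$. For small $\epsilon_\pm$ there are small holomorphic functions $w_\pm$ on the two sides of the circle such that the maps $f_{\epsilon_\pm,w_\pm(t)}(t)$ glue to a quasi-map of the same degree. It depends continuously on $\epsilon_\pm$, and equals $f_{\epsilon,0}$ when $\epsilon_+=\epsilon_-=\epsilon$.
\end{lemma}

\begin{proof}
On the circle, the implicit function theorem gives $\psi$ with $f_{\epsilon_+,w+\psi}(t)=f_{\epsilon_-,w}(t)$ in $U$, and $\psi=0$ when $\epsilon_+=\epsilon_-$. Solve for $w_\pm$ as above. The two lifts to $\widehat Y$ differ on the circle by a factor close to $1$. By Morera's theorem they define holomorphic sections of a line bundle of the original degree.
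\end{proof}

\begin{lemma}\label{lem:onebase}
Let $V$ be a dominant component of $\{c_i=0\}\subset\bM_k(S)$. A general member of $V$ has no base point other than $t_i$.
\end{lemma}

\begin{proof}
Take coordinates $(\epsilon,w)$ on the normalization at a point over a general point of $V$, such that $\epsilon=0$ maps to $V$ and $f_{\epsilon,w}\in\cM_k(S)$ for $\epsilon\neq0$. Apply Lemma \ref{lem:match} to a small general circle around $t_i$. For $\epsilon_+\epsilon_-\neq0$ we obtain maps to $U$ satisfying the pins. They are free and form a connected set, so they lie in $\cM_k(S)$. For $\epsilon_+=0\ne\epsilon_-$ we obtain members of $\{c_i=0\}$ close to $f_{0,0}$, hence of $V$. Their only base point is $t_i$, with the same multiplicity as for $f_{0,0}$.
\end{proof}

\subsection{A family with connected fibres}
Fix a very general point $o\in U$. Let $W$ be the very free locus of a component of some $\cM_l(\infty,o)$. Then $q\colon W\to U$, $q(\gamma)=\gamma(0)$, is a smooth morphism. Call $W$ \emph{connecting} if $o\in q(W)$. Connecting families exist: compose a very free member with $t\mapsto t+1/t$. The next argument follows Koll\'ar \cite{Kol00}.

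\begin{lemma}\label{lem:W}
There is a connecting family $W$ such that the general fibre of $q$ is connected and $U\setminus q(W)$ has codimension at least two.
\end{lemma}

\begin{proof}
The second property always holds. A prime divisor through $o$ meets the open set $q(W)$. Any other one is ample, so it meets a member of $W$ away from $o$, and $W$ is invariant under reparametrizations fixing $\infty$.

Let $U_W\to U$ be the normalization of $U$ in the algebraic closure of $\CC(U)$ in $\CC(W)$, and choose $W$ for which its degree is minimal. The map $W\to U_W$ lifts each $\gamma\in W$ to a curve $\widetilde\gamma$ in $U_W$. Take a general $\gamma$ and any line $C$ through a general point of $\gamma$. Smoothing $\gamma\cup C$ with $o$ fixed gives a connecting family $W'$. The smooth space of pointed free trees that partially compactifies $W'$ maps to $U_{W'}$.

Slide the node along $\gamma$ to $o$. Then $C$ tends to a line $C_o$ through $o$. So this space contains $\gamma_1\cup C_o$ for every $\gamma_1\in W$, and we get a map $U_W\to U_{W'}$ over $U$. By minimality it is an isomorphism. Hence $\gamma\cup C$ lifts to $U_W$, and by continuity the lift of $\gamma$ is $\widetilde\gamma$. Thus $C$ lifts through a general point of $\widetilde\gamma$, which is a general point of $U_W$.

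It follows that the cover splits completely over a general line. A general line would meet a branch divisor transversally at a general point, so there is none. Since $U$ is simply connected, $U_W=U$.
\end{proof}

Fix such a $W$. Over a dense Zariski open set $U'\subset U$, the map $q$ is a topological fibre bundle with connected fibres \cite{Ver}.
\begin{equation}\label{eq:lift}
\parbox{0.85\textwidth}{A continuous map from a closed disc to $q(W)$, which leaves $U'$ only at finitely many interior points, lifts to $W$.}
\end{equation}
To see this, lift small discs around these points by local sections of $q$. Join them by arcs to a contractible set, and lift the arcs using connectedness of the fibres. The rest of the disc is a collar over $U'$, to which homotopy lifting applies.

\subsection{Inserting a layer of rational curves}

\begin{lemma}\label{lem:layer}
Let $\phi_\sigma(t,w)\in U$ be holomorphic for $t$ near the unit circle and $w$ near $0\in\CC^m$, submersive in $w$, and continuous in $\sigma\in[0,\infty]$. Let $\Phi_\sigma(t)\in W$ be a continuous lift of $\phi_\sigma(t,0)$ for $|t|=1$. There is $\rho<1$ such that, for all large $N$, there are holomorphic maps
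\[
w_\sigma\colon\{|t|\le\rho\}\to\CC^m,\qquad F_\sigma\colon\{\rho\le|t|\le\infty\}\to U,
\]
continuous in $\sigma$, with $w_\sigma$ small, $F_\sigma(\infty)=o$, and $F_\sigma(t)=\phi_\sigma(t,w_\sigma(t))$ for $|t|=\rho$. The map $F_\sigma$ is uniformly close to $t\mapsto\Phi_\sigma(t/|t|)(t^N)$. If $\phi_0$ and $\Phi_0$ do not depend on $t$, we can arrange that $F_0(t)=\Phi_0(t^N)$.
\end{lemma}

\begin{proof}
Let $\mathcal F\supset W$ be the very free locus of $\cM_l$. Evaluation at $0$ and $\infty$ is a submersion $\mathrm{ev}\colon\mathcal F\to U\times U$. Replace $\mathcal F$ by an affine variety which is an affine bundle over it, and lift $\Phi$. Embed this variety in some $\CC^M$, and compose $\mathrm{ev}$ with a holomorphic retraction of a neighbourhood.

Choose linear maps $A_\sigma(t)\colon\CC^{2n}\to\CC^M$, continuous in $(\sigma,t)$, with image transverse to the fibre of $\mathrm{ev}$ at $\Phi_\sigma(t)$. Replace $\Phi_\sigma$ and $A_\sigma$ by close Fej\'er means, which are Laurent polynomials in $t$. The inverse function theorem on the slices $\Phi_\sigma(t)+A_\sigma(t)\CC^{2n}$ gives curves $\Psi_\sigma(t,y,y')\in\mathcal F$ joining $y$ to $y'$. They are holomorphic for $t$ near an annulus $\rho\le|t|\le1/\rho$ and $(y,y')$ near $(\phi_\sigma(t,0),o)$.

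Use coordinates near $o$. For small holomorphic functions $u,v$ on the annulus put
\[
G(t)=\Psi_\sigma\bigl(t,\phi_\sigma(t,u(t)),o+v(t)\bigr)(t^N).
\]
Since $t^N$ is exponentially small on the inner circle and exponentially large on the outer one, we can write
\[
G=\phi_\sigma(t,u+\psi)\ \text{ on }|t|=\rho,\qquad G=o+v+\psi'\ \text{ on }|t|=1/\rho,
\]
where $\psi,\psi'$ are functions of $(t,u(t),v(t))$ that tend to zero in $C^3$ as $N\to\infty$. The system $u=-\Pi_-\psi$, $v=-\Pi_+\psi'$ is then solved by the contraction principle. Here $u$ extends outward from the inner circle and $v$ extends inward from the outer one.

Now $w_\sigma=u+\psi=\Pi_+\psi$ extends to the inner disc. Also $v+\psi'=\Pi_-\psi'$ extends to the outer disc and vanishes at $\infty$, which extends $G$ to $F_\sigma$. For constant data, make all choices holomorphic and independent of $t$. Then $u=v=0$ is the solution.
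\end{proof}

At a singular point $P$ we have $Y=\CC^n/\Gamma_P$ locally, with $\Gamma_P$ acting freely off the origin. A \emph{one-ended curve} is a map $\PP^1\to Y$ that sends $\CC$ to $U$ and $\infty$ to such a point $P$. It has a monodromy $g\in\Gamma_P$ and defines a twisted curve in $\cY$. In eigencoordinates of $g$, its components near $\infty$ are $t^{-\alpha_j}$ times holomorphic functions, with $0\le\alpha_j<1$. Put $\age g=\sum\alpha_j$. If $g\ne1$, then all $\alpha_j$ are positive, and by Riemann--Roch a free one-ended curve of degree $h$ moves in a space of dimension
\begin{equation}\label{eq:dim}
n+nh-\age g .
\end{equation}

\begin{proposition}\label{prop:link}
\begin{enumerate}
\item[(a)] For every family $\cN$, of degree $h$, there is $k$ such that $(k-h)[s']\cdot\bN\subset\bM_k$ and $(k-h)[s']\cdot\bN(s,x)\subset\bM_k(s,x)$ for all $s'\in\PP^1$.
\item[(b)] The degree of any class in $H_2(U,\ZZ)$ is congruent modulo $\ZZ$ to the degree of a free rational curve in $U$.
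\item[(c)] Every $g\in\Gamma_P\setminus\{1\}$ is the monodromy of a free one-ended curve.
\end{enumerate}
\end{proposition}

\begin{proof}
All curves produced by Lemma \ref{lem:layer} pass through $o$, and so are free.

(a) Let $f_w$ be a chart of $\cN$ at a general member $f$. Then $f$ lies in $q(W)$ and $f(\infty)\in U'$. Compactify $\CC$ to a closed disc by a circle at infinity, and lift $f$ to a map $\Phi$ from this disc to $W$ by \eqref{eq:lift}. Apply Lemma \ref{lem:layer} to $\phi_\sigma(t,w)=f_w(\sigma t)$ and $\Phi_\sigma(t)=\Phi(\sigma t)$.

For $\sigma<\infty$ the maps $f_{w_\sigma(t)}(\sigma t)$ and $F_\sigma$ glue to a path of free curves in $U$. It starts at $\Phi_0(t^N)\in\cM_{lN}$, so it stays in $\cM_{lN}$. As $\sigma\to\infty$ these curves converge to the union of the member $f_{w_\infty(0)}$ of $\cN$ and a free curve. In this free tree we can deform the first component to a general member of $\cN$, move the node along it, and smooth with one of its points fixed. Taking closures gives (a) with $k=lN$.

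(b) By Lemma \ref{lem:W} and the Hurewicz theorem, $H_2(U,\ZZ)=\pi_2(q(W))$. Represent a class $\beta$ by a generic disc with boundary mapped to a point $y\in U'$. Lift it, and let $\Phi(t)$ be the boundary loop of the lift. Apply Lemma \ref{lem:layer} with $\phi(t,w)=y+w$. The resulting curve is homologous to $N$ times a member of $W$, plus the sphere swept out by the paths $\Phi(t)|_{[0,\infty]}$. The lifted disc gives a homology between this sphere and $\pm\beta$. Reversing the disc if necessary proves (b).

(c) In eigencoordinates of $g$ take $\phi(t,w)=\bigl(t^{\alpha_j}(a_j+w_j)\bigr)_j$ with $a$ small and general. The loop $\phi(t,0)$ lies in $U'$, so it lifts to a loop in $W$. Apply Lemma \ref{lem:layer} and exchange $0$ and $\infty$.
\end{proof}

\section{Splitting off lines}\label{sec:descent}

In this section we use Proposition \ref{prop:conn} to bound the dimension of every family of free curves in terms of its degree. This determines the index and the singularities of $Y$.

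\subsection{Balanced families}
An irreducible set $V$ of quasi-maps is \emph{balanced} if evaluation at $l=\lfloor\dim V/n\rfloor$ general points maps it dominantly to $Y^l$. We consider sets of two kinds:
\begin{enumerate}
\item[(i)] a dominant component of $\{c=0\}\subset\bM_k(s,x)$, with $s\ne\infty$;
\item[(ii)] the closure of a family, or of a component of the space of free one-ended curves with a given monodromy $g\neq1$.
\end{enumerate}

\begin{lemma}\label{lem:bal}
Given $V$ of either kind, there is a balanced $V'$ of the same kind, of degree larger by an integer $j\ge0$. In case (i) it contains $j[\infty]\cdot V$. In case (ii) it has the same monodromy.
\end{lemma}

\begin{proof}
Let $\rho_i(V)$ be the dimension of the image of $V$ in $Y^i$ under evaluation at $i$ general points. Let $l\ge1$ be maximal with $\rho_l(V)=nl$, and put $\delta(V)=\dim V-\rho_{l+1}(V)$. Suppose that $V$ is not balanced. Then $\delta(V)>0$.

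A general $f\in V$ is determined by $f^\flat$; in case (i) this is Lemma \ref{lem:onebase}. So evaluation at a further general point $s'$ is nonconstant on a general fibre of $V\dashrightarrow Y^{l+1}$. By Lemma \ref{lem:basic}(a), for general $x'$ the divisor $\{f(s')\in D_{x'}\}\subset V$ has a component $V_0$ with the same image in $Y^{l+1}$ as $V$.

By \eqref{eq:tooth}, whose proof also applies to one-ended curves, $[s']\cdot V_0$ lies in the closure of a space of curves with the extra pin $(s',x')$. In case (ii) let $V_1$ be a component of this closure containing $[s']\cdot V_0$. In case (i) let $V_1$ be such a component of the locus $\{c=0\}$ in it, where $c$ still refers to $s$. Then $\dim V_1=\dim V$. A general member of $V_1$ has $f(s')=x'$; in case (i) this is again Lemma \ref{lem:onebase}. As $x'$ varies, the $V_1$ sweep out a set $V'$ of the same kind as $V$, of dimension $\dim V+n$, containing $[s']\cdot V$. In case (i) the automorphisms of $\PP^1$ fixing $s$ preserve $V$ and $V'$, so $V'$ also contains $[\infty]\cdot V$.

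The image of $V_1$ in $Y^{l+1}$ contains that of $V$. Suppose that they agree for general evaluation points, and let the last point tend to $s'$. Then the image of $V$ at these points contains $Y^l\times\{x'\}$ for general $x'$, contradicting the choice of $l$. Hence
\[
\rho_{l+1}(V')=n(l+1),\qquad \rho_{l+2}(V')>n+\rho_{l+1}(V).
\]
So $\delta(V')<\delta(V)$, and the process terminates.
\end{proof}

\subsection{Base points at a pin}

\begin{proposition}\label{prop:split}
Let $V$ be of kind (i). There is $j\ge0$ such that every $f\in V$ satisfies
\[
j[\infty]\cdot f=[s]\cdot f',\qquad f'\in\bM_{k+j-1},\quad f'(s)\in\widehat D_x .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bal} we may assume that $V$ is balanced. As $\dim V=nk-1$, a general member satisfies $k-1$ further very general pins. Proposition \ref{prop:conn} gives the conclusion for this member, and the conclusion is a closed condition.
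\end{proof}

We will need a weaker statement without the dominance assumption. First observe that one-ended curves can be closed up. Let $\gamma$ be a free one-ended curve of degree $h$, with monodromy of order $r\ge1$. Let $\gamma_2$ be a general deformation of it with the same end point and monodromy. The cover $\gamma'(t)=\gamma_2(t^{2r-1})$ has the inverse monodromy. So $\gamma\cup\gamma'$ is a free twisted tree, and it smooths to a family $\cN$. Taking $\gamma$ as the handle and using Proposition \ref{prop:link}(a), we get
\begin{equation}\label{eq:close}
(k-h)[\infty]\cdot\gamma\in\bM_k\quad\text{for some $k$ depending only on the deformation class of $\gamma$.}
\end{equation}

\begin{lemma}\label{lem:bubble}
Let $f\in\bM_k(s,x)$ have a base point of multiplicity $\mu>0$ at $s$. Then $\mu\ge1$, and if $\mu=1$ then $f^\flat(s)\in U$.
\end{lemma}

\begin{proof}
We first show that a curve $\gamma$ through a very general point $x$ has degree $h\ge1$ if it lies in $U$, and $h>1$ if it is one-ended. In the second case take $\gamma'$ as above. In the first case take a very free curve through a general point of $\gamma$. In both cases $\gamma'$ moves in a dominant set while $\gamma$ and $x$ stay fixed.

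Make $\gamma'$ the handle, with the node over $s$, and smooth keeping $x$ fixed. By Proposition \ref{prop:link}(a), $h[s]\cdot\gamma'$ lies in a set of kind (i) after adding base points at $\infty$. Proposition \ref{prop:split} gives $h\ge1$. If $h=1$, it also puts the node in $D_x\subset U$, which excludes the one-ended case.

Now suppose that the lemma fails. Since $x$ is very general, there is a holomorphic family $f_{\epsilon,w}$ such that $f_{\epsilon,w}\in\cM_k$ for $\epsilon\ne0$, the points $x(w)=f_{\epsilon,w}(s)$ fill an open set, and every $f_{0,w}$ violates the lemma in the same way. After a base change in $\epsilon$ and a general choice of the origin of $w$, this extends to a family of stable maps whose type is constant on $\epsilon=0$. The tree over $s$ has degree $\mu$ and contains a noncontracted component $R$ through $x(w)$.

Reparametrize the family so that $R$ becomes the handle and the old handle lies over $\infty$, and include translations of $t$ among the parameters $w$. The new limit family is dominant. Apply Lemma \ref{lem:match} to a small circle around $\infty$, with $\epsilon=0$ on the side of $\infty$ and $\epsilon\neq0$ on the other side. Remove the base point at $\infty$.

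This gives a curve $\gamma$ which lies in $U$ or is one-ended. Its degree is that of $R$ together with the part of the tree beyond $R$, so it is at most $\mu$. If it equals $\mu$, the rest of the tree is contracted, so $\gamma(\infty)$ is singular whenever the original points $f^\flat_{0,w}(s)$ are. Varying the origin of $w$, we obtain such curves through every point of an open set. This contradicts the first paragraph.
\end{proof}

\subsection{The degree bound}
For an effective divisor $Z$, let $\bM_k[Z]\subset\bM_k$ be the closed set of quasi-maps of the form $Z\cdot f_1$. For a singular point $P$, let $\bM_k[Z,P]$ be the closed subset on which $f_1(\infty)\in\widehat P$.

\begin{proposition}\label{prop:bound}
Let $j\ge1$ and $h=k-\deg Z$. If infinitely many members of $\bM_k[Z]$ satisfy $j$ very general pins, then $h\ge j$. If the same holds for $\bM_k[Z,P]$, then $h>j$.
\end{proposition}

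\begin{proof}
We use induction on $j$. The closure of the set of these members has positive dimension and lies in each $\bM_k(t_i,x_i)$. So it contains some $f$ with $c_1(f)=0$. Let $I\ni1$ be the set of $i$ with $f(t_i)=0$. By Lemma \ref{lem:bubble}, the base divisor of $f$ is at least $Z+\sum_{i\in I}[t_i]$.

If $I=\{1,\dots,j\}$, then $h\ge j$. If equality held in the second case, $f^\flat$ would be the constant map to $P$ and the multiplicity at $t_1$ would be one. This contradicts Lemma \ref{lem:bubble}.

Otherwise $f(t_i)=x_i$ for some $i$. Since this pin is very general with respect to $(t_1,x_1)$, any component of $\{c_1=0\}\subset\bM_k(t_1,x_1)$ containing $f$ is dominant. By Proposition \ref{prop:split}, $m[\infty]\cdot f=[t_1]\cdot f'$ for some $m$, where $f'(t_1)\in\widehat D_{x_1}$ and
\[
f'\in\bM_{k+m-1}[Z'],\qquad Z'=Z+m[\infty]+\sum_{i\in I\setminus\{1\}}[t_i].
\]
In the second case $f'\in\bM_{k+m-1}[Z',P]$. Also $f'$ satisfies the pins with $i\notin I$.

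There are countably many possibilities for $(I,m)$, so we may take them to be the same for all very general pins. Vary $(t_1,x_1)$ with the other pins fixed. This leaves $Z'$ unchanged. It produces infinitely many $f'$, because by Lemma \ref{lem:basic}(a) no fixed $f'$ has $f'(t_1)\in\widehat D_{x_1}$ for a dense set of $(t_1,x_1)$. We have $k+m-1-\deg Z'=h-|I|$, so the inductive hypothesis for $j-|I|$ pins concludes the proof.
\end{proof}

\begin{theorem}\label{thm:index}
The class $H$ is represented by a line bundle on $\cY$ with $-K_\cY\sim nH$. Every singular point $P$ has type $\frac1p(1,\dots,1)$, and $T_P\cY\cong H_P^{\oplus n}$ as a representation of $\Gamma_P$.
\end{theorem}

\begin{proof}
Suppose that a family has degree $h\notin\ZZ$. By Lemma \ref{lem:bal} we may take it balanced. Its dimension is $n(h+1)$, so infinitely many members satisfy $\lfloor h\rfloor+1$ pins. This contradicts Propositions \ref{prop:link}(a) and \ref{prop:bound}.

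Thus free curves in $U$ have integral degree. By Proposition \ref{prop:link}(b), so do all classes in $H_2(U,\ZZ)$. As $H_1(U,\ZZ)=0$, the class $c_1(U)$ is divisible by $n$ in $H^2(U,\ZZ)$. The Kummer sequence shows that $-K_U$ has an algebraic $n$-th root, and this root extends to $\cY$.

Let $g\in\Gamma_P\setminus\{1\}$, and let $h$ be the degree of a free one-ended curve with monodromy $g$. We claim that
\begin{equation}\label{eq:age}
h\notin\ZZ,\qquad \age g\ge n\,(h-\lfloor h\rfloor).
\end{equation}
By Lemma \ref{lem:bal} we may assume that its deformation space is balanced. If the dimension \eqref{eq:dim} exceeded $n\lceil h\rceil$, infinitely many members would satisfy $\lceil h\rceil$ pins. By \eqref{eq:close} and Proposition \ref{prop:bound} this would give $h>\lceil h\rceil$. So $\age g\ge n(h+1-\lceil h\rceil)$. Since $\age g<n$, the claim follows.

Such a curve $\gamma$ exists by Proposition \ref{prop:link}(c). Let $r$ be the order of $g$. The free curve $\gamma(t^m)$ has monodromy $g^m$ and degree $mh$. By \eqref{eq:age}, $mh\notin\ZZ$ for $0<m<r$, while $rh\in\ZZ$. So we can choose $m$, prime to $r$, with $mh\equiv1-1/r$ modulo $\ZZ$. Then $\age g^m\ge n(1-1/r)$, which forces every exponent $\alpha_j$ of $g^m$ to be $1-1/r$. Hence $g^m$ is a scalar. Its exponent on $H_P$ is the fractional part of the degree $mh$, which is also $1-1/r$. Since $g$ is a power of $g^m$ and was arbitrary, the theorem follows.
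\end{proof}

\section{The classification}\label{sec:class}

In this section we identify the ring $R=\bigoplus_{k\ge0}H^0(\cY,kH)$. By Kawamata--Viehweg vanishing and duality, $H^i(\cY,kH)=0$ if $i>0$ and $k>-n$, and also if $i<n$ and $k<0$. In particular $R$ is Cohen--Macaulay. Since each $\Gamma_P$ acts faithfully on $H_P$, the cone $\operatorname{Spec}R$ is smooth away from its vertex. Let $P_1,\dots,P_s$ be the singular points of $Y$, with orders $p_1,\dots,p_s\ge2$.

\begin{lemma}\label{lem:RR}
We have $H^n=2-\sum_i(1-1/p_i)$ and $h^0(H)=n+2-s$.
\end{lemma}

\begin{proof}
Let $X\to Y$ be the blow-up of the $P_i$. It is smooth, and its exceptional divisors $E_i\cong\PP^{n-1}$ have normal bundle $\cO(-p_i)$. Put $E=\sum E_i$. By Theorem \ref{thm:index},
\[
H'=\lfloor H\rfloor=H-\sum_i\frac{E_i}{p_i},\qquad H'|_{E_i}=\cO(1),\qquad K_X+E=-nH' .
\]
Since $X$ is the coarse space of the blow-up of $\cY$, we have $H^i(X,\lfloor kH\rfloor)=H^i(\cY,kH)$.

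Put $\chi(t)=\chi(X,tH')$. For $0<j<n$ we have $\lfloor-jH\rfloor=-jH'-\sum\lceil j/p_i\rceil E_i$. It differs from $-jH'$ by the sheaves $\cO_{E_i}(-j+mp_i)$ with $0\le mp_i<j$, which are acyclic. Thus $\chi(-j)=0$. Also $\chi(0)=1$, and
\[
\chi(-n)=\chi(K_X+E)=(-1)^n\chi(\cO_X(-E))=(-1)^n(1-s).
\]
These values give
\[
\chi(t)=\binom{t+n-1}{n-1}\Bigl(1+\frac{2-s}{n}\,t\Bigr).
\]
So $h^0(H)=\chi(1)=n+2-s$ and $(H')^n=2-s$. Finally $H^n=(H')^n+\sum1/p_i$.
\end{proof}

As $H^n>0$, either $s\le2$, or $s=3$ and $(p_i)$ is one of $(2,2,r)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$.

\begin{theorem}\label{thm:main}
Let $Y$ be a projective variety of dimension $n\ge3$ with quotient singularities and Picard number one. Then $Y$ has a causal family if and only if it is the quotient of a Du Val hypersurface by a finite group acting freely outside a finite set.
\end{theorem}

\begin{proof}
The existence of the family is proved in Section \ref{sec:ex}. For the other direction we may assume, as above, that $U$ is simply connected, and must show that $Y$ is a Du Val hypersurface. If $s=0$, then $Y$ is a Fano manifold of index $n$, hence a quadric \cite{KO}. Assume that $s\ge1$. Every section of $H$ vanishes at the $P_i$.

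\emph{The base locus.} Let $x$ be general. A section of $H$ vanishing to second order at $x$ vanishes on every line through $x$. A member of $|H|$ has degree one on lines, so it is a prime divisor. It cannot equal $D_x$, since it contains $P_1$. Hence a basis of the $n+1-s$ dimensional space of sections vanishing at $x$ has independent differentials there. So $|H|$ maps $Y$ dominantly to $\PP^{n+1-s}$.

Suppose that the base locus has dimension $b\ge1$. By Lemma \ref{lem:basic}(a), the lines through $x$ that meet it sweep out a projective variety $F\subset U$ of dimension at least $b$. The sections vanishing at $x$ have two zeros on each of these lines, so they vanish on $F$. Hence $b\le s-1$. If $b=s-1$, these sections cut out a complete intersection of dimension $b$, containing both $F$ and the base locus. Since $H$ is Cartier on $U$, this gives $H^n>H^b\cdot F\ge1$. But $H^n\le1$ for $s\ge2$. We conclude that the base locus is finite if $s\le2$, and has dimension at most one if $s=3$.

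Therefore $n-1$ general sections $z_1,\dots,z_{n-1}$ cut out a curve $B\subset\cY$. The Koszul complex gives $H^0(\cO_B)=\CC$ and $H^1(\cO_B)=0$.

\emph{The curve $B$ is smooth.} Suppose that $s\le2$. Then $n$ general sections cut out a finite substack of degree $H^n$. It contains the $P_i$, each of degree $1/p_i$, and for $s=1$ it also contains a general point of $Y$. By Lemma \ref{lem:RR} these points exhaust its degree, so it is reduced. Thus $B$ is smooth at the base points, and by Bertini's theorem it is smooth elsewhere.

Suppose that $s=3$, and let $B'\subset Y$ be a reduced component of the coarse curve. Then $H^1(\cO_{B'})=0$, so $B'$ is a smooth rational curve. The maximal ideal of $P_i$ pulls back to $\cO_X(-E_i)$. Hence the strict transform of $B'$ has intersection number $0$ or $1$ with each $E_i$, and
\[
H\cdot B'\in\ZZ+\sum_{i\in J}\frac1{p_i}\qquad\text{for some }J\subset\{1,2,3\}.
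\]
For the four triples, the least positive number of this form is $1/r$, $1/6$, $1/12$, $1/30$ respectively. In each case this is $H^n=H\cdot B$. So $B$ is irreducible and generically reduced, hence reduced. Its coarse curve is smooth and is transverse to each $E_i$, so $B$ is smooth.

\emph{The ring.} By adjunction $H|_B=-K_B$. So $B$ is the orbifold line with orbifold points of orders $p_i$. The ring $R/(z_1,\dots,z_{n-1})$ is Cohen--Macaulay of dimension two, and so equals
\[
\bigoplus_{k\geq0} H^0(B,-kK_B)=\CC[u_1,u_2,u_3]/(F_0).
\]
Lifting the generators and the relation along the regular sequence $(z_i)$ gives $R=\CC[z,u]/(F)$ with $F(0,u)=F_0(u)$.
\end{proof}

\begin{corollary}\label{cor:quadric}
A Fano manifold of dimension $n\ge3$ and Picard number one with a locally unsplit dominating family of rational curves of anticanonical degree $n$ is a quadric.
\end{corollary}

\begin{proof}
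Fano manifolds are simply connected, and this is the case $s=0$.
\end{proof}

\section{Examples}\label{sec:ex}

In this section we construct the causal families on Du Val hypersurfaces and compute their cones. Such a hypersurface $Y$ has quotient singularities, and $-K_Y=\cO(n)$ by adjunction. Its cone is an isolated hypersurface singularity of dimension at least four, hence factorial \cite[Exp.~XI]{SGA2}. So $Y$ has Picard number one. Its singular points are the orbifold points of the curve $\{z=0\}$.

\begin{theorem}\label{thm:ex}
A Du Val hypersurface of dimension $n\ge3$ has a unique causal family. Its VMRT is an irreducible hypersurface of degree $d!/(d_1!\,d_2!\,d_3!)$, which is smooth exactly in type $A$ with $\min(a,b)=1$.
\end{theorem}

\begin{proof}
Fix a general point $\widehat x$ of the cone, over $x\in Y$. Consider the nonconstant polynomial curves $\gamma(t)=(z(t),u(t))$ with
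\[
\gamma(0)=\widehat x,\qquad F(\gamma)=0,\qquad z_1\text{ constant},\qquad\deg z_i\le1,\qquad\deg u_i\le d_i .
\]
Every rational curve of degree one through $x$ in the smooth locus has this form, uniquely up to scaling $t$ once a point over $x$ is marked. Modulo this scaling, the curves $\gamma$ form a closed subscheme
\[
\cK_x\subset\PP(1^{n-2};\,1,\dots,d_1;\,1,\dots,d_2;\,1,\dots,d_3)
\]
defined by $d$ equations of degrees $1,\dots,d$. The ambient space has dimension $n-2+d$.

We claim that every $\gamma$ defines a morphism of degree one from $\PP^1$ to the smooth locus. This is clear unless $z$ is constant. In that case put $h=\max_i(\deg u_i)/d_i\in(0,1]$, and let $u^\infty\ne0$ be the vector of coefficients of the $t^{hd_i}$. We must show that $h=1$ and that $u^\infty$ is not an orbifold point.

Suppose that this fails for general $\widehat x$. Then for general $z$ the smooth affine surface $\{F(z,\cdot)=0\}$ is dominated by a one-parameter family $u(t,\sigma)$ of curves for which it fails, with constant $h$. We have $F_0(u^\infty)=0$, so some partial derivative of $F_0$, say the first, is nonzero at $u^\infty$. The residue form of the surface pulls back to $J\,dt\wedge d\sigma$, where
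\[
J=\frac{\partial_tu_2\,\partial_\sigma u_3-\partial_tu_3\,\partial_\sigma u_2}{\partial F/\partial u_1}
\]
is a nonzero polynomial in $t$. The denominator has degree $h(d-d_1)$, and the numerator has degree at most $h(d_2+d_3)-1$. So $0\le\deg J\le h-1$. Hence $h=1$, and the top coefficient
\[
d_2u_2^\infty\,\partial_\sigma u_3^\infty-d_3u_3^\infty\,\partial_\sigma u_2^\infty
\]
of the numerator is nonzero. This means that $u^\infty$ moves on the curve $\{z=0\}$, so it is not an orbifold point. This proves the claim.

These curves are free and birational onto their images. Hence $\cK_x$ is smooth of dimension $n-2$. It is therefore a complete intersection, and so is connected. This gives a unique causal family. Its tangent map is defined by the coordinates of weight one and is birational, so
\[
\deg\cC_x=L^{n-2}=\frac{d!}{d_1!\,d_2!\,d_3!}.
\]

The coordinate ring of $\cK_x$ is the section ring of $L$. If two of the $d_i$ exceed one, it has at least two generators and only one relation in degree two. It is then not generated in degree one, so $\cC_x$ is singular. Otherwise we are in type $A$ with, say, $a=1$. The equations of degrees $1,\dots,b$ eliminate the coefficients of $u_3$, and $\cC_x\cong\cK_x$ is smooth.
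\end{proof}

To complete the proof of Theorem \ref{thm:main}, let a finite group act on $Y$, freely outside a finite set. By Lemma \ref{lem:basic}(a), the lines through a general point avoid this set. So they map to the smooth locus of the quotient, with the same anticanonical degree. Each maps birationally, since an automorphism preserving a line would fix one of its points. Their images form a causal family.

\section{Cayley structures}\label{sec:cayley}

In this section we answer the question of \cite[\S2.1]{KM}. The argument does not use the previous sections.

Cayley's cubic $\frac13(y^2)^3+y^0(y^3)^2-y^1y^2y^3=0$ is ruled by the lines spanned by
\[
e_0-\lambda e_1,\qquad e_1-3\lambda e_2+3\lambda^2e_3,\qquad\lambda\in\PP^1 .
\]
Its normalization is the smooth cubic scroll \cite[Thm.~9.2.1]{Dol}. The directrix of the scroll and the ruling $\lambda=0$ both map isomorphically onto the double line $\langle e_0,e_1\rangle$. The normalization map is an immersion except at their common point. The derivative of the ruling with respect to $\lambda$ is a linear map from the corresponding $2$-plane to the quotient of $\CC^4$ by that plane. It is invertible except at $\lambda=0$, and we call this ruling \emph{torsal}.

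\begin{theorem}\label{thm:cayley}
Cayley's ruled cubic is not the VMRT at a general point of a locally unsplit dominating family of rational curves on a smooth projective fourfold.
\end{theorem}

\begin{proof}
Suppose that it is, on a fourfold $X$. The curves have anticanonical degree four, and $\cK_x$ is the cubic scroll. The double lines define a rank two distribution $\mathcal D$ on an open subset of $X$.

Let $\ell\subset\cK_x$ be a ruling or the directrix. The $\PP^1$-bundle of curves over $\ell$ has a section with normal bundle $L^{-1}|_\ell=\cO(-1)$, which is contracted to $x$. So it defines a finite morphism from a plane $\Pi\cong\PP^2$ to $X$. This morphism is immersive at the vertex, with tangent plane $\tau(\ell)$. The lines of $\Pi$ through a nearby point $x'$ form a deformation of $\ell$ in $\cK_{x'}$. Let $\Pi_1$ and $\Pi_2$ be the planes of the directrix and of the torsal ruling. The directrix deforms only to the directrix, so $\Pi_1$ is tangent to $\mathcal D$.

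We show that $\Pi_2$ is also tangent to $\mathcal D$. The planes of the rulings foliate the five-dimensional space of pairs consisting of a point and a ruling. So $\Pi_2$ moves in a three-parameter family. Its normal fields $\nu_1,\nu_2,\nu_3$ span the normal spaces near $x$. The minors $\nu_i\wedge\nu_j$ are sections of $\det T_X\otimes K_{\Pi_2}=\cO(1)$. Hence the map
\[
x'\longmapsto\{\nu:\nu(x')=0\}\in\PP\langle\nu_1,\nu_2,\nu_3\rangle
\]
is linear, and has constant rank near $x$. Its differential at $x'$ is identified with the derivative of the normal field vanishing at $x'$, which is the derivative of the ruling of $\cC_{x'}$. This is not invertible at $x$, and hence at no nearby point. So $\Pi_2$ is tangent to the torsal ruling, and thus to $\mathcal D$, near $x$.

Therefore $\Pi_1$ and $\Pi_2$ have the same germ at $x$, and the same image. Let $\Sigma$ be the normalization of this image. At a point of $\cK_x$ where $\tau$ is immersive, the curve has normal bundle $\cO(1)^2\oplus\cO$, so a nonzero normal field vanishing at $x$ has no other zero. Thus each $\Pi_i\to X$ is an immersion off one line through the vertex. It is also an immersion at the vertex, and hence outside a finite set.

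So both $\Pi_i$ induce the universal cover of the smooth locus of $\Sigma$. They are therefore isomorphic over $X$, by an isomorphism matching their vertices. Then the directrix and the torsal ruling parametrize the same pointed curves, although they are distinct curves in $\cK_x$. This is a contradiction.
\end{proof}

\end{document}
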